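\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\G}{\Gamma}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\title{The full group C$^*$-algebras of real and complex hyperbolic lattices are primitive}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which lattices in a connected semisimple Lie group $G$, with trivial centre and no compact factors, have a primitive full group C$^*$-algebra. For an irreducible lattice this happens exactly when $G$ is $SO_0(n,1)$ or $PU(n,1)$, and the algebra then has uncountably many inequivalent faithful irreducible representations. For a subring $R$ of a number field, $C^*(PSL(n,R))$, $n\geq 2$, is primitive if and only if $n=2$ and $R$ has finitely many units. We also obtain primitivity for all icc discrete subgroups of $PU(n,1)$ and all icc cubulated hyperbolic groups.

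\bigskip
\noindent{\bf MSC 2020}: Primary: 46L05. Secondary: 22D25, 22E40, 20F67.

\smallskip
\noindent{\bf Keywords}: full group C$^*$-algebra, primitivity, lattice, Bianchi group, bending, complementary series
\end{abstract}

\section{Introduction}

A C$^*$-algebra is primitive if it has a faithful irreducible representation. For the full C$^*$-algebra $C^*(\G)$ of a countable group $\G$, this means that a single irreducible unitary representation of $\G$ weakly contains all the others. Such a group must be icc, that is, its nontrivial conjugacy classes must be infinite. For amenable groups there is no other obstruction \cite{Mur}.

Much less is known for nonamenable groups, and P.\ de la Harpe has asked for further examples \cite[Problem 25]{dH}. The main classes in the literature are the following:
\begin{itemize}
\item[i)] nonabelian free groups (H.\ Yoshizawa \cite{Y}, M.D.\ Choi \cite{Cho}), and certain free products with a free group (see G.J.\ Murphy \cite{Mur});
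\item[ii)] the modular group $PSL(2,\Z)=\Z_2*\Z_3$ (E.\ B\'edos and T.\ Omland \cite{BO1}), and then all free products of two nontrivial amenable groups except $\Z_2*\Z_2$ \cite{BO2};
\item[iii)] with the same exception, free products of two nontrivial groups whose full C$^*$-algebras are residually finite dimensional (K.\ Dykema and F.\ Torres-Ayala \cite{DT}; see \cite{TA} for some amalgams of finite dimensional algebras).
\end{itemize}
B\'edos and Omland also show in \cite{BO1} that $C^*(PSL(2,\Z))$ has uncountably many inequivalent faithful irreducible representations, and that property (T) prevents $C^*(PSL(n,\Z))$ from being primitive for $n\geq 3$.

The positive results above all start from a free product decomposition. Here we regard the modular group as a lattice instead. Our main result is that both assertions about $PSL(2,\Z)$ hold for \emph{every} lattice in $SO_0(n,1)$ or $PU(n,1)$, and indeed for every non-elementary discrete subgroup without nontrivial finite normal subgroups (cf.\ Theorem \ref{main}). Apart from Fuchsian groups, these lattices are one-ended and have vanishing first $\ell^2$-Betti number. They include the Bianchi groups, such as $PSL(2,\Z[i])$. The same theorem covers many groups acting on trees and cube complexes, and finite index subgroups of products of all these groups.

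The proof goes as follows. Given two representations $\pi_1,\pi_2$ of $\G$, we build a third one which resembles $\pi_1$ near the identity and $\pi_2$ near a distant element $w$. To do so we tensor $\pi_1\oplus\pi_2$ with a representation having an almost invariant vector, and we bend the result along all translates of a wall separating $e$ from $w$ (Theorem \ref{glue}). The translates may cross, so $\G$ need not split. What is needed is a positive definite function which is close to $1$ on a given finite set and vanishes near a point at infinity. For $PU(n,1)$ we extract such functions from the complementary series (Lemma \ref{pd}). Bending goes back to Thurston and to Johnson and Millson \cite{JM}, and the rule that crossing walls carry commuting operators is familiar from Haglund and Wise \cite{HW}. Surgery far from a base point is used for permutation actions in \cite{FLMS}.

No other irreducible lattice has a primitive full C$^*$-algebra, so we obtain a complete classification of lattices (Theorem \ref{lattices}) and of the groups $PSL(n,R)$ over subrings of number fields (Corollary \ref{rings}). In the absence of property (T), the obstruction is the spectral gap property of higher rank lattices, which is stated as a conjecture in \cite[Conjecture 105]{BS2} and proved in the recent preprint \cite{SG}. We claim no priority for that property. The Appendix gives a direct proof of the version we need, which allows infinitely many places.

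\section{On primitivity of full group C$^*$-algebras and lattices}

Throughout, $\G$ is a countable discrete group with unit $e$, viewed inside the unitary group of $C^*(\G)$. Representations of groups are unitary, and ucp stands for unital completely positive. A positive definite function $\varphi$ is normalized if $\varphi(e)=1$. We use freely that a separable C$^*$-algebra is primitive exactly when it is prime \cite{Ped}.

By a \emph{graph} we mean a set $X$ with a symmetric and reflexive adjacency relation $\sim$. It is \emph{simply connected} if filling in all its triangles gives a connected, simply connected $2$-complex. For $A\subseteq X$, let $\partial A$ be the set of vertices adjacent both to a vertex in $A$ and to a vertex outside $A$.

Our basic tool is the following gluing theorem.

\begin{theorem}\label{glue}
Let $\G$ act on a simply connected graph $X$ with base vertex $o$. Let $e\in F\subseteq\G$, let $w\in\G$, and let $\varphi$ be a normalized positive definite function on $\G$. Assume that there are subsets $A,Z\subseteq X$ such that
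\begin{itemize}
\item[a)] $Fo\cap A=\emptyset$ and $wFo\subseteq A$,
\item[b)] $Z$ is connected and contains $Fo\cup wFo$,
\item[c)] $\varphi(g)=\varphi(w^{-1}gw)=0$ whenever $g\neq e$ and $g\,\partial A$ meets $\partial A\cup Z$.
\end{itemize}
Then for any two representations $\pi_1,\pi_2$ of $\G$ on the same Hilbert space $\cH$, there is a ucp map $\Theta:C^*(\G)\to(\pi_1(\G)\cup\pi_2(\G))''$ with
$$\Theta(g)=\varphi(g)\pi_1(g),\qquad \Theta(wgw^{-1})=\varphi(g)\pi_2(g)\qquad(g\in F).$$
\end{theorem}

\begin{proof}
Write $\varphi(g)=\langle\sigma(g)\zeta,\zeta\rangle$ for a representation $\sigma$ and a unit vector $\zeta$. Put $\pi=(\sigma\otimes\pi_1)\oplus(\sigma\otimes\pi_2)$, and define isometries on $\cH$ by
$$V_0\xi=(\zeta\otimes\xi,0),\qquad J\xi=(0,\zeta\otimes\xi),\qquad V_1=\pi(w)J.$$
For all $g$ we have $V_0^*\pi(g)V_1=0=V_1^*\pi(g)V_0$ and
$$V_0^*\pi(g)V_0=\varphi(g)\pi_1(g),\qquad V_1^*\pi(g)V_1=\varphi(w^{-1}gw)\pi_2(w^{-1}gw).$$
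Let $p=V_0V_0^*+V_1V_1^*$ and $u=V_0V_1^*+V_1V_0^*+1-p$. Thus $u$ is a self-adjoint unitary with $uV_0=V_1$ and $uV_1=V_0$. Put $p_g=\pi(g)p\pi(g)^*$ and $u_g=\pi(g)u\pi(g)^*$. Condition c) gives
\begin{equation}\label{orth}
p_g\,p=0\quad\text{if $g\neq e$ and $g\,\partial A$ meets $\partial A\cup Z$.}
\end{equation}

For $x\in X$, let $E(x)=\{g\in\G : x\in g\,\partial A\}$. If $g,h\in E(x)$ are distinct, then $h^{-1}g\,\partial A$ meets $\partial A$, so $p_gp_h=0$. Hence, for $D\subseteq E(x)$, the strongly convergent sum
$$u_D=1+\sum_{g\in D}(u_g-1)$$
is a self-adjoint unitary, and $u_Du_{D'}=u_{D\triangle D'}$ for $D,D'\subseteq E(x)$.

Let $\theta$ be the indicator function of $A$. For $x\sim y$ put
$$D(x,y)=\{g:\theta(g^{-1}x)\neq\theta(g^{-1}y)\}\subseteq E(x),\qquad c(x,y)=u_{D(x,y)}.$$
If $x,y,z$ are mutually adjacent, then $D(y,z)=D(x,y)\triangle D(x,z)\subseteq E(x)$, and so $c(x,y)c(y,z)=c(x,z)$. As $X$ is simply connected, multiplication along paths extends $c$ to all pairs of vertices, and this identity then holds for all $x,y,z$. Since $D(hx,hy)=hD(x,y)$, we also have $c(hx,hy)=\pi(h)c(x,y)\pi(h)^*$. Therefore
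$$\rho(g)=c(o,go)\,\pi(g)$$
defines a representation of $\G$. We set $\Theta=V_0^*\rho(\cdot)V_0$.

Let $x\sim y$ lie in $Z$. By (\ref{orth}), $u_g-1$ annihilates $V_0$ and $V_1$ for every $g\in D(x,y)\setminus\{e\}$. Moreover, $e\in D(x,y)$ exactly when $\theta(x)\neq\theta(y)$. Thus
\begin{equation}\label{flat}
c(x,y)V_{\theta(y)}=V_{\theta(x)},\qquad\text{equivalently}\qquad V_{\theta(x)}^*c(x,y)=V_{\theta(y)}^*.
\end{equation}
By connectedness, (\ref{flat}) holds for all $x,y\in Z$.

Now let $g\in F$. From (\ref{flat}) we get $\Theta(g)=V_0^*\pi(g)V_0=\varphi(g)\pi_1(g)$. We also get $\rho(w)J=c(o,wo)V_1=V_0$, whence
$$\Theta(wgw^{-1})=J^*\rho(g)J=V_1^*\,c(wo,wgo)\,\pi(wg)J=V_1^*\pi(wg)J=\varphi(g)\pi_2(g).$$

Finally, let $v$ be a unitary commuting with $\pi_1(\G)$ and $\pi_2(\G)$. Then $\tilde v=(1\otimes v)\oplus(1\otimes v)$ commutes with $\pi(\G)$ and satisfies $\tilde vV_i=V_iv$. So $\tilde v$ commutes with every $u_g$, hence with $\rho(\G)$, and $v$ commutes with the range of $\Theta$.
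\end{proof}

To apply Theorem \ref{glue} we need some standard facts on hyperbolic spaces \cite{BH,DSU}. Let $X$ be a complete geodesic Gromov hyperbolic space, not necessarily proper, with boundary $\partial_\infty X$ and base point $o$. Let $(x|y)$ be the Gromov product at $o$, and fix $\delta$ with
$$(x|z)\geq\min\{(x|y),(y|z)\}-\delta\qquad(x,y,z\in X\cup\partial_\infty X).$$
For $\omega\in\partial_\infty X$, the function $x\mapsto(x|\omega)$ is $1$-Lipschitz on $X$ and is at most $d(o,x)$. We have $x_j\to\omega$ if and only if $(x_j|\omega)\to\infty$. When $\omega$ is understood, we write
$$\Omega_s=\{x\in X:(x|\omega)>s\}.$$

The powers of a loxodromic isometry $h$ converge to its attracting point $h^+$, uniformly outside any neighbourhood of its repelling point $h^-$. An isometric action of $\G$ is \emph{non-elementary} if there are two loxodromic elements without a common fixed point. The limit set $\Lambda$ is then perfect and completely metrizable, $\G$ acts minimally on it, and the pairs $(h^+,h^-)$ are dense in $\Lambda\times\Lambda$. A loxodromic element $a$ is \emph{WPD} \cite{BF} if for each $L$ there is $m\in\N$ such that only finitely many $g\in\G$ move both $o$ and $a^mo$ by at most $L$. This is automatic for a proper action.

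Call $\G$ \emph{admissible} if it has no nontrivial finite normal subgroup and one of the following holds:
\begin{itemize}
\item[(I)] $\G$ is a non-elementary discrete subgroup of $PU(n,1)$ for some $n\geq2$. Here $X$ denotes complex hyperbolic $n$-space.
\item[(II)] $\G$ acts on a countable CAT(0) cube complex whose $1$-skeleton $X$ is Gromov hyperbolic (a tree, for instance), and the action on $X$ is non-elementary and has a WPD element.
\end{itemize}
The isometry group of real hyperbolic $n$-space is a closed subgroup of $PU(n,1)$, so (I) includes the real case.

\begin{theorem}\label{main}
Let $\G$ be an admissible group or, more generally, a finite index subgroup of a product $\G_1\times\dots\times\G_m$ of admissible groups, $m\geq1$. Then $C^*(\G)$ is primitive, and it has uncountably many pairwise inequivalent faithful irreducible representations.
\end{theorem}

We prepare the proof with two lemmas.

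\begin{lemma}\label{point}
Let $\G$ be admissible. Then there is $\omega\in\Lambda$ for which no sequences $g_j\in\G\setminus\{e\}$ and $x_j\in X$ satisfy
$$\sup_j d(o,g_jo)<\infty,\qquad x_j\to\omega,\qquad g_jx_j\to\omega.$$
\end{lemma}

\begin{proof}
For $L\in\N$, let $O_L$ be the set of points of $\Lambda$ having an open neighbourhood $U$ in $X\cup\partial_\infty X$ such that only finitely many $g$ satisfy $d(o,go)\leq L$ and $gU\cap U\neq\emptyset$. Each $O_L$ is open in $\Lambda$, and $O=\bigcap_LO_L$ is $\G$-invariant.

Let $a$ be a WPD element. We claim that $a^+\in O$. Otherwise there are $L$, distinct elements $g_j$ with $d(o,g_jo)\leq L$, and points $x_j\in X$ with $x_j\to a^+$ and $g_jx_j\to a^+$. By the Morse lemma there is $c$ such that, for each $m\in\N$, all geodesics from $o$ to points close enough to $a^+$ pass within $c$ of $a^mo$. Fix $m$ and let $j$ be large. Then $a^mo$ is within $c$ of $[o,g_jx_j]$, and $g_ja^mo$ is within $c$ of $g_j[o,x_j]$. These two geodesics end at the same point and start within $L$ of each other, so their Hausdorff distance is bounded in terms of $L$ and $\delta$. Also, the distances from $o$ to $a^mo$ and to $g_ja^mo$ differ by at most $L$. Hence $d(a^mo,g_ja^mo)\leq L'$ for all large $j$, with $L'$ independent of $m$. This contradicts WPD and proves the claim. By minimality, each $O_L$ is dense.

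The elements fixing three given boundary points move $o$ by a bounded amount. If one of the points is $a^+$, they therefore form a finite group. So the kernel of the action on $\Lambda$ is finite, hence trivial, and some finite set $E\subseteq\Lambda$ has trivial pointwise stabilizer. Suppose that $g$ fixes a nonempty open set $U\subseteq\Lambda$ pointwise. Choose a loxodromic $h$ with $h^+\in U$ and $h^-\notin E$. Then $h^mE\subseteq U$ for large $m$, so $g=e$.

By Baire's theorem, some $\omega\in O$ thus has trivial stabilizer. If sequences as in the statement existed, then $g_j$ would take only finitely many values, because $\omega\in O$. A value taken infinitely often would fix $\omega$, which is impossible.
\end{proof}

\begin{lemma}\label{pd}
Let $\G$ be admissible, $\omega\in\partial_\infty X$, $F\subseteq\G$ finite and $\varepsilon>0$. Then there are $s>0$ and a normalized positive definite function $\varphi$ on $\G$ such that $|\varphi-1|<\varepsilon$ on $F$, and $\varphi(g)=0$ whenever $go\in\Omega_s$.
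\end{lemma}

\begin{proof}
\emph{Case (I).} We realize $X$ as the unit ball of $\C^n$, with $o=0$ and $|z|=\tanh d(0,z)$. Its boundary is the sphere $S$, which we equip with its invariant probability measure. On $\C^{1+n}$ put $[x,y]=x_0\bar y_0-\sum_{i\geq1}x_i\bar y_i$, and write $\hat\xi=(1,\xi)$. The action of $g\in U(n,1)$ is given by $g\hat\xi=j(g,\xi)\,\widehat{g\xi}$ with $j(g,\xi)\in\C$, and its Jacobian on $S$ is $|j(g,\xi)|^{-2n}$.

We first recall the complementary series. For $0<t<1/2$ let
$$(If)(\eta)=\int_S|1-\langle\xi,\eta\rangle|^{-2t}f(\xi)\,d\xi .$$
On spherical harmonics of bidegree $(p,q)$, the operator $I$ is the scalar
$$c_t\,\frac{(t)_p\,(t)_q}{(n-t)_p\,(n-t)_q},$$
where $c_t>0$ and $(t)_p=t(t+1)\cdots(t+p-1)$; see \cite[Corollary 5.3]{FL}, and also \cite{JW}. These numbers are positive and bounded, and their inverses grow polynomially. So $I$ is a bijection of $C^\infty(S)$, and $\|I^{-1}h\|_{L^2}\leq C\|h\|_{C^N}$ for some $C$ and $N$.

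Let $\cK$ be the completion of $C^\infty(S)$ for the inner product $(f,f')=\langle If,f'\rangle_{L^2}$, and put $(\sigma(g)f)(g\xi)=|j(g,\xi)|^{2n-2t}f(\xi)$. A change of variables gives
\begin{gather}
(\sigma(g)f,f')=\iint\big|[g\hat\xi,\hat\eta]\big|^{-2t}f(\xi)\overline{f'(\eta)}\,d\xi\,d\eta,\label{coef}\\
(I\sigma(g)f)(g\eta)=|j(g,\eta)|^{2t}\,(If)(\eta).\label{inter}
\end{gather}
In particular, $\sigma$ extends to a unitary representation of $PU(n,1)$ on $\cK$.

For $g\in PU(n,1)$ with $r=d(0,g0)>0$, let $\alpha_g,\beta_g\in S$ be the directions of $g0$ and $g^{-1}0$. We claim that, for fixed smooth $f$ and $f'$,
\begin{equation}\label{asym}
(\sigma(g)f,f')=(2e^{-r})^{2t}\Big((If)(\beta_g)\,\overline{(If')(\alpha_g)}+O(e^{-r})\Big),
\end{equation}
with a constant depending only on $n,t,\|f\|_\infty,\|f'\|_\infty$. By the Cartan decomposition and the $U(n)$-invariance of $I$, we may assume that
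$$g\hat\xi=(\cosh r+\xi_1\sinh r,\ \sinh r+\xi_1\cosh r,\ \xi_2,\dots,\xi_n),$$
so that $\alpha_g=-\beta_g=(1,0,\dots,0)$. Put $Q_r=2e^{-r}[g\hat\xi,\hat\eta]$ and $Q=(1+\xi_1)(1-\bar\eta_1)$. Then
$$Q_r-Q=e^{-2r}(1-\xi_1)(1+\bar\eta_1)-2e^{-r}\sum_{i\geq2}\xi_i\bar\eta_i .$$
With $b=2t+1$, the mean value theorem gives
$$\big||Q_r|^{-2t}-|Q|^{-2t}\big|\leq6e^{-r}\big(|Q_r|^{-b}+|Q|^{-b}\big).$$
Since $b<n$, the integral $M=\int_S|1-\xi_1|^{-b}d\xi$ is finite, and $\iint|Q|^{-b}=M^2$. Further,
$$|Q_r|\geq|1+\xi_1\tanh r|\,|1-\langle g\xi,\eta\rangle|\geq\tfrac12|1+\xi_1|\,|1-\langle g\xi,\eta\rangle|,$$
so integrating first in $\eta$ gives $\iint|Q_r|^{-b}\leq2^bM^2$. Inserting these estimates in (\ref{coef}) proves (\ref{asym}). It follows that all coefficients of $\sigma$ vanish at infinity.

Next we show that
$$\mathcal D=\{f\in C^\infty(S): If\text{ vanishes near }\omega\}$$
is dense in $\cK$. A vector $v\in\cK$ is determined by the distribution $h\mapsto(I^{-1}h,v)$, which has order at most $N$. If $v\perp\mathcal D$, this distribution is supported at $\omega$. So $\mathcal D^\perp$ is finite dimensional. By (\ref{inter}) it is invariant under the stabilizer of $\omega$ in $PU(n,1)$, which is closed and noncompact. Unitary matrices of a fixed positive size cannot tend to zero, so $\mathcal D^\perp=0$.

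By (\ref{coef}) and dominated convergence, $(\sigma(g)1,1)\to1$ as $t\to0$, for each $g$. We may therefore choose $t$, and then a unit vector $f\in\mathcal D$, so that the normalized positive definite function
$$\psi(g)=(\sigma(g)f,f)^{2n+1}$$
satisfies $|\psi-1|<\varepsilon/2$ on $F$. Let $U\subseteq S$ be a neighbourhood of $\omega$ on which $If=0$. For $L>0$, consider the symmetric set
$$D_L=\{g\in\G: d(0,g0)>L,\text{ and }\alpha_g\in U\text{ or }\beta_g\in U\}.$$
On $D_L$ we have $\psi(g)=O(e^{-(2n+1)d(0,g0)})$ by (\ref{asym}). As $\G$ is discrete, a comparison of volumes shows that $O(e^{2nr})$ of its elements satisfy $d(0,g0)\leq r$. Hence $\tau_L=\sum_{g\in D_L}|\psi(g)|$ tends to $0$ as $L\to\infty$. The function $\psi1_{D_L}$ is hermitian with $\ell^1$-norm $\tau_L$, so $\tau_L1_{\{e\}}-\psi1_{D_L}$ is positive definite. Thus
$$\varphi=(1+\tau_L)^{-1}\big(\psi+\tau_L1_{\{e\}}-\psi1_{D_L}\big)$$
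is normalized, positive definite and zero on $D_L$. For large $L$ it satisfies $|\varphi-1|<\varepsilon$ on $F$. For $s$ large, $go\in\Omega_s$ implies $g\in D_L$.

\medskip
\emph{Case (II).} We take $o$ to be a vertex and modify the function $(1-t)^{d(o,go)}$, which is well known to be positive definite (cf.\ \cite{NR}). Mark each hyperplane independently with probability $t\in(0,1)$. For a vertex $x$, let $C(x)$ be the set of vertices not separated from $x$ by a marked hyperplane. These sets partition the vertices. Put
$$k(g,h)=\mathbb P\big(C(go)=C(ho),\ C(go)\cap g\Omega_s=\emptyset,\ C(ho)\cap h\Omega_s=\emptyset\big).$$
This kernel is left invariant and is an average of positive definite kernels. So $\psi(g)=k(e,g)$ is positive definite, and it vanishes when $go\in\Omega_s$. If $q_s$ is the probability that $C(o)$ meets $\Omega_s$, then
$$1\geq\psi(g)\geq(1-t)^{d(o,go)}-2q_s .$$
It suffices to show that $q_s\to0$ for fixed $t$, since we may then take $\varphi=\psi/\psi(e)$ with $t$ small and $s$ large.

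Let $r\in\N$. Choose a vertex $y\in\Omega_{r+\delta}$, and let $p$ be the vertex at distance $r$ from $o$ on a geodesic $[o,y]$. For any vertex $z\in\Omega_{r+\delta}$ we have $(y|z)\geq r$, hence $(p|z)\geq r-\delta$. But $(p|z)$ is the number of hyperplanes separating $o$ from both $p$ and $z$. So if $C(o)$ meets $\Omega_{r+\delta}$, then at most $\delta$ of the $r$ hyperplanes separating $o$ from $p$ are marked. The probability of this tends to $0$ as $r\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume first that $\G$ is admissible. Let $\G_0$ be a subgroup of finite index, $F\ni e$ a finite set, and $\varepsilon>0$. Choose $\omega$ by Lemma \ref{point}, and then $\varphi$ and $s$ by Lemma \ref{pd}. We will verify the hypotheses of Theorem \ref{glue} with some $w\in\G_0$.

Declare two points of $X$ adjacent when their distance is at most $\ell$. For $\ell$ large enough this graph is simply connected, by Rips' theorem \cite[III.$\Gamma$.3.23]{BH}. Let $B$ be a closed ball about $o$ containing $Fo$. For $j\in\N$, let $Y_j$ be the union of $B$ and all geodesic segments from $o$ to points of $\Omega_j$. We claim that for some $j$,
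\begin{equation}\label{sep}
\varphi(g)=0\quad\text{whenever $g\neq e$ and $g\Omega_j\cap Y_j\neq\emptyset$.}
\end{equation}
If not, there are $g_j\neq e$ with $\varphi(g_j)\neq0$, and $x_j\in\Omega_j$ with $y_j=g_jx_j\in Y_j$. As $\varphi$ is hermitian, neither $g_jo$ nor $g_j^{-1}o$ lies in $\Omega_s$. Since $x_j\to\omega$, we get $(g_j^{-1}o|x_j)\leq s+\delta$ for large $j$. Hence
$$d(o,y_j)=d(g_j^{-1}o,x_j)\geq d(o,x_j)-2(s+\delta)\to\infty .$$
So $y_j$ eventually lies on a geodesic from $o$ to $\Omega_j$, and $(y_j|\omega)\geq\min\{d(o,y_j),j\}-\delta$. Thus $y_j\to\omega$, which in turn gives $(g_jo|y_j)\leq s+\delta$ for large $j$. But then
$$d(o,g_jo)=(g_jo|g_jx_j)+(g_j^{-1}o|x_j)\leq2(s+\delta),$$
contrary to Lemma \ref{point}.

Fix $j$ as in (\ref{sep}), and write $\Omega=\Omega_j$ and $Y=Y_j\supseteq\Omega$. Let $A=\Omega_{j'}$, where $j'$ exceeds both $j+\ell$ and the radius of $B$. Then $A$ misses $B$, and all points adjacent to a point of $A$ lie in $\Omega$. Take a loxodromic element with both fixed points sufficiently close to $\omega$. A suitable high power $w$ of it lies in $\G_0$ and satisfies
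$$w(X\setminus A)\subseteq A,\qquad\text{equivalently}\qquad X\setminus A\subseteq wA.$$
It follows that $wB\subseteq A$, $B\subseteq wA$ and $\partial A\subseteq\Omega\cap w\Omega$. Put $Z=B\cup[o,wo]\cup wB$. Conditions a) and b) of Theorem \ref{glue} are clear. Both $wo$ and $w^{-1}o$ lie in $A$, so $[o,wo]\subseteq Y\cap wY$, and hence $\partial A\cup Z\subseteq Y\cap wY$. If $g\,\partial A$ meets $\partial A\cup Z$, then both $g\Omega$ and $w^{-1}gw\,\Omega$ meet $Y$. So c) follows from (\ref{sep}).

\medskip
Now let $\G$ have finite index in $P=\G_1\times\dots\times\G_m$, and regard $C^*(\G)$ as a subalgebra of $C^*(P)$. Let $\tau$ be a faithful unital representation of $C^*(P)$, and put $\pi_1=\tau\otimes1$ and $\pi_2=1\otimes\tau$. The algebras $M_i=(\pi_1(\G_i)\cup\pi_2(\G_i))''$ commute with one another. We apply the first part and Theorem \ref{glue} to each $\G_i$ and its subgroup $\G\cap\G_i$, letting $F$ increase to $\G_i$ and $\varepsilon$ tend to $0$. The resulting ucp maps have commuting ranges, so their products are ucp maps on the maximal tensor product $C^*(P)$ \cite[Theorem 3.5.3]{BrO}. We obtain $w_k\in\G$ and ucp maps $\Theta_k$ on $C^*(P)$ such that, in norm,
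$$\Theta_k(g)\to\pi_1(g),\qquad\Theta_k(w_kgw_k^{-1})\to\pi_2(g)\qquad(g\in P).$$

Let $\Theta_k=U_k^*\rho_k(\cdot)U_k$ be a Stinespring dilation. For $g\in P$ we have
$$\|\rho_k(g)U_k-U_k\pi_1(g)\|^2\leq2\|\Theta_k(g)-\pi_1(g)\|\to0,$$
and likewise $\|\rho_k(w_kgw_k^{-1})U_k-U_k\pi_2(g)\|\to0$. By linearity and density, both limits persist when $g$ is replaced by any element of $C^*(P)$. Consequently
\begin{equation}\label{limit}
\Theta_k(a\,w_kbw_k^{-1}\,a')\to\tau(aa')\otimes\tau(b)\qquad(a,a',b\in C^*(\G)).
\end{equation}
If $a$ and $b$ are nonzero, it follows that $aw_kb\neq0$ for large $k$. So $C^*(\G)$ is prime, and therefore primitive.

Suppose that the range of a faithful irreducible representation contained a nonzero compact operator. Then $C^*(\G)$ would contain a projection $p\neq0,1$ with $pC^*(\G)p=\C p$. Taking $a=a'=b=p$ in (\ref{limit}), we would find that $\tau(p)\otimes\tau(p)$ is a multiple of $\tau(p)\otimes1$, which is false. Now an irreducible representation of a separable C$^*$-algebra whose range contains no nonzero compact operator shares its kernel with uncountably many pairwise inequivalent irreducible representations \cite[4.7.2]{Di}. As in \cite{BO1}, this gives the second assertion.
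\end{proof}

\begin{corollary}\label{icc}
Let $\G$ be one of the following:
\begin{itemize}
\item[a)] a discrete subgroup of $PU(n,1)$, for example a Kleinian group;
\item[b)] a word hyperbolic group acting properly and cocompactly on a CAT(0) cube complex;
\item[c)] a group acting minimally on a tree, fixing no end, such that the stabilizers of some two vertices have finite intersection;
\item[d)] a finitely generated right-angled Artin group.
\end{itemize}
Then $C^*(\G)$ is primitive if and only if $\G$ is icc.
\end{corollary}

\begin{proof}
By \cite{Mur} we need only treat nonamenable icc groups. These have no nontrivial finite normal subgroup. In a) and b) the action is proper and non-elementary, so $\G$ is admissible. In c) the tree is countable by minimality, and the action is non-elementary with a WPD element by \cite[Section 4]{MO}. In d) the centre is trivial, so $\G$ is a product of noncyclic, directly indecomposable right-angled Artin groups. Each of these is torsion free, nonamenable, and acts on a tree as in c) \cite[Section 6]{MO}. In all cases Theorem \ref{main} applies.
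\end{proof}

We turn to the converse direction. Say that a group has \emph{property (R)} if its only irreducible representation with almost invariant vectors is the trivial one. Property (T) implies (R), and (R) passes to quotients. The next statement extends \cite[Proposition 3]{BO1}.

\begin{proposition}\label{neg}
Let $\G_1\times\G_2$ be a normal subgroup of finite index in $\G$. If $\G_1$ is nontrivial, normal in $\G$, and has property (R), then $C^*(\G)$ is not primitive.
\end{proposition}

\begin{proof}
Suppose that $\pi$ is a faithful irreducible representation of $C^*(\G)$. It weakly contains the trivial representation. Its restriction to $\G_1\times\G_2$ is a finite sum of irreducible representations, so one of these, say $\pi_0$, has almost invariant vectors. The restriction of $\pi_0$ to $\G_1$ is factorial. Its kernel in $C^*(\G_1)$ is therefore prime, and so it is also the kernel of an irreducible representation. The latter has almost invariant vectors, hence is trivial. Thus $\pi_0$ is trivial on $\G_1$. The $\G_1$-fixed vectors of $\pi$ now form a nonzero $\G$-invariant subspace. So $\pi$ is trivial on $\G_1$, a contradiction.
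\end{proof}

Let $G$ be a nontrivial connected semisimple Lie group with trivial centre and no compact factors, and let $\G$ be a lattice in $G$. By \cite[Theorem 5.22]{Ra} we can write $G=H_1\times\dots\times H_m$, where each $\G\cap H_i$ is an irreducible lattice in $H_i$ and the product of these lattices has finite index in $\G$.

\begin{theorem}\label{lattices}
With this notation, $C^*(\G)$ is primitive if and only if each $H_i$ is isomorphic to $SO_0(n_i,1)$ or $PU(n_i,1)$ for some $n_i\geq2$. In that case it has uncountably many pairwise inequivalent faithful irreducible representations.
\end{theorem}

\begin{proof}
Suppose that every $H_i$ is of the stated form. The projection $\G_i$ of $\G$ to $H_i$ contains $\G\cap H_i$ with finite index, so it is a lattice. It is a non-elementary discrete subgroup of $PU(n_i,1)$, and by the Borel density theorem in $H_i$ it has no nontrivial finite normal subgroup. Since $\G$ has finite index in $\G_1\times\dots\times\G_m$, Theorem \ref{main} applies.

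Suppose that some $H_i$ is not of this form. If $H_i$ is simple, then it has property (T), and so does $\G\cap H_i$ \cite{BHV}. Otherwise $\G\cap H_i$ has property (R), by Corollary \ref{R} in the Appendix. In both cases Proposition \ref{neg} shows that $C^*(\G)$ is not primitive.
\end{proof}

\begin{corollary}\label{rings}
Let $R$ be a unital subring of a number field, and let $n\geq2$. Then $C^*(PSL(n,R))$ is primitive if and only if $n=2$ and $R$ has finitely many units, that is, $R$ is $\Z$ or an order in an imaginary quadratic field.
\end{corollary}

\begin{proof}
Let $k$ be the fraction field of $R$, with ring of integers $\cO$. The ring $R\cap\cO$ spans $k$ over $\Q$, so it contains $q\cO$ for some integer $q\geq1$. The ring $R\cO$ lies between $\cO$ and $k$. It is therefore the ring $\cO_S$ of $S$-integers for a possibly infinite set $S$ of places containing the archimedean ones. We have $q\cO_S\subseteq R\subseteq\cO_S$. Hence $SL(n,R)$ is a congruence subgroup of $SL(n,\cO_S)$, and $R^\times$ has finite index in $\cO_S^\times$. By Dirichlet's unit theorem, $R^\times$ is finite exactly when $|S|=1$.

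If $|S|=1$, then $SL(n,R)$ is a lattice in $SL(n,\R)$ or $SL(n,\C)$. We conclude by Theorem \ref{lattices}, since $PSL(2,\R)\simeq SO_0(2,1)$ and $PSL(2,\C)\simeq SO_0(3,1)$, while the rank is at least two for $n\geq3$. If $|S|\geq2$, then $PSL(n,R)$ has property (R) by Corollary \ref{R}, and Proposition \ref{neg} applies with $\G_2$ trivial.
\end{proof}

\begin{remark}
The groups $PSL(2,\Z[\sqrt2])$ and $PSL(2,\Z[1/p])$ are icc and have the Haagerup property, so these two conditions together do not imply primitivity. Also, $PSL(2,\Z[\sqrt2])$ and $PSL(2,\Z)\times PSL(2,\Z)$ are lattices in the same Lie group, so primitivity is not an invariant of measure equivalence among icc groups. We do not know whether $C^*(\G)$ is primitive for every icc word hyperbolic group with the Haagerup property. The only missing ingredient is Lemma \ref{pd}.
\end{remark}

\section{Appendix}

This appendix establishes property (R) for the lattices in products used above. For finitely many simple factors, it can also be deduced from \cite[Theorem 1.1]{SG}. That theorem says that a representation of a higher rank irreducible lattice has spectral gap if no nonzero subrepresentation of it extends to the ambient group. We do not use it below.

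Let $G=G_1\times G_2$ be a second countable locally compact group, and let $\G$ be a lattice in $G$. Give $G/\G$ its invariant probability measure. Let $\kappa$ be the representation of $G$ on $L^2(G/\G)$, and let $\kappa_0$ be its restriction to the space $L^2_0$ of functions of mean zero.

\begin{proposition}\label{gap}
Assume that
\begin{itemize}
\item[a)] there are compact subgroups $K_i\subseteq G_i$ such that $(G,K_1\times K_2)$ is a Gelfand pair;
\item[b)] each $G_i$ carries a symmetric probability measure $\mu_i$ with $\sup_\tau\|(\kappa_0\otimes\tau)(\mu_i)\|<1$, where $\tau$ runs over the representations of $G_i$.
\end{itemize}
Then $\G$ has property (R).
\end{proposition}

\begin{proof}
We replace $\mu_i$ by a convolution power and average it on both sides over $K_i$. So we may assume that $\mu_i$ is $K_i$-bi-invariant and that the supremum in b) is at most $1/16$. For scalar or Hilbert space valued $L^2$-functions $f$ on $G/\G$ we then have
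\begin{equation}\label{Q}
\|\kappa(\mu_i)f\|_2\leq\tfrac1{16}\|f\|_2+\Big\|\int f\Big\|.
\end{equation}

Let $\pi$ be an irreducible representation of $\G$, and let $\Pi=\mathrm{Ind}_\G^G\,\pi$ act on the $L^2$-sections of the associated Hilbert bundle over $G/\G$. Write $\{\xi,\eta\}\in L^1(G/\G)$ for the pointwise inner product of two sections, and $|\xi|$ for the pointwise norm. Let $W_i$ be the spectral subspace of $P_i=\Pi(\mu_i)$ for $[1/2,1]$, and let $S_i$ be the contraction $(2P_i|_{W_i})^{-1}$. Note that $W_1$ is $G_2$-invariant and $W_2$ is $G_1$-invariant. For $\xi\in W_i$ we have $\xi=2P_iS_i\xi$, so almost everywhere
\begin{equation}\label{jensen}
|\xi|\leq2\,\kappa(\mu_i)|S_i\xi|,\qquad|\xi|^2\leq4\,\kappa(\mu_i)\big(|S_i\xi|^2\big).
\end{equation}

\emph{Step 1: the unit ball of $W_i$ is bounded in $L^4$.} Let $h(s)$ be the supremum of $\|(|\xi|-s)_+\|_2$ over this ball. For $\xi$ in the ball, the function $f=(|S_i\xi|-s)_+$ is supported on a set of measure at most $s^{-2}$, so $\int f\leq\|f\|_2/s$. By (\ref{jensen}), $(|\xi|-2s)_+\leq2\kappa(\mu_i)f$. Now (\ref{Q}) gives
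$$h(2s)\leq2\big(\tfrac1{16}+\tfrac1s\big)h(s)\leq\tfrac14h(s)\qquad(s\geq16).$$
Hence $h(s)=O(s^{-2})$. The set where $|\xi|>2s$ thus has measure at most $h(s)^2s^{-2}=O(s^{-6})$, uniformly in $\xi$. This gives the $L^4$-bound.

\emph{Step 2: Gram matrices.} For a linear contraction $\Phi:\C^N\to W_1$, let $F_\Phi$ be the positive matrix valued function on $G/\G$ with $\langle F_\Phi z,z\rangle=|\Phi z|^2$. Give matrices the Hilbert--Schmidt norm, and put $c_N=\sup_\Phi\|F_\Phi\|_2$. This is finite by Step 1. By (\ref{jensen}),
$$0\leq F_\Phi\leq4\,\kappa(\mu_1)F_{S_1\Phi}.$$
The Hilbert--Schmidt norm is monotone on positive matrices, and the mean of $F_{S_1\Phi}$ is a contraction. So (\ref{Q}) yields $c_N\leq c_N/4+4\sqrt N$, and hence $c_N\leq6\sqrt N$.

\emph{Step 3: $\{\eta,v\}$ is constant for all $\eta\in W_1$ and $v\in W_2$.} For $v\in W_2$, define $T_v:W_1\to L^2_0$ by $T_v\eta=\{\eta,v\}-\langle\eta,v\rangle$. Let $\|v\|\leq1$, let $\eta_1,\dots,\eta_N\in W_1$ be orthonormal, and let $\Phi$ be the corresponding isometry. Pointwise we have $\sum_j|\{\eta_j,v\}|^2\leq\|F_\Phi\|\,|v|^2$. Steps 1 and 2 and the Cauchy--Schwarz inequality give
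$$\sum_{j=1}^N\|T_v\eta_j\|^2\leq C^2\sqrt N,$$
with $C>0$ independent of $v$, $N$ and the $\eta_j$. So the spectral projection of $T_v^*T_v$ for $(C^2N^{-1/2},\infty)$ has rank less than $N$. Cutting by this projection, we obtain
\begin{equation}\label{split}
T_v=T'+T'',\qquad\|T'\|_{HS}\leq CN^{1/4},\qquad\|T''\|\leq CN^{-1/4}.
\end{equation}

For bounded $T:W_1\to L^2_0$, put $\Psi(T)=\int\kappa_0(g)\,T\,\Pi(g)^{-1}d\mu_2(g)$. The map $\Psi$ is contractive for the operator norm. By b), applied to the conjugate of the representation of $G_2$ on $W_1$, it has norm at most $1/16$ on Hilbert--Schmidt operators. Testing against bounded functions of mean zero shows that $T_{P_2v}=\Psi(T_v)$ for $v\in W_2$. Hence $T_v=2^l\,\Psi^l(T_{S_2^lv})$ for all $l\in\N$. We apply (\ref{split}) to $S_2^lv$ with $N=4^{4l}$, and find
$$\|T_v\|\leq2^lC\,(16^{-l}4^l+4^{-l})=2C\,2^{-l}.$$
Thus $T_v=0$.

\emph{Step 4: $W=W_1\cap W_2$ has dimension at most one.} For $\xi,\eta\in W$ and $g_i\in G_i$, the function
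$$\{\Pi(g_1g_2)\xi,\eta\}=\kappa(g_1)\{\Pi(g_2)\xi,\Pi(g_1^{-1})\eta\}$$
is constant by Step 3. So $\{\xi,\eta\}=\langle\xi,\eta\rangle$ for all $\xi,\eta$ in the closed span $E$ of $\Pi(G)W$. Suppose that $E$ were an orthogonal sum of nonzero invariant subspaces $E'$ and $E''$. Then the closed span of $L^\infty(G/\G)E'$ would be orthogonal to $E''$, and invariant under both $\Pi(G)$ and $L^\infty(G/\G)$. By Mackey's imprimitivity theorem, this contradicts the irreducibility of $\pi$. So $E$ is zero or irreducible. The vectors of $W$ lie in the ranges of $P_1$ and $P_2$, so they are fixed by $K_1\times K_2$. Now a) gives $\dim W\leq1$.

\medskip
Finally, suppose that $\pi$ has almost invariant vectors. By continuity of induction, $\Pi$ has a sequence of almost invariant unit vectors $\xi_l$. Then $P_i\xi_l-\xi_l\to0$ for $i=1,2$. As $P_1$ and $P_2$ commute, the distance from $\xi_l$ to $W$ tends to $0$. By Step 4, a subsequence converges to a $G$-invariant unit vector. So $\pi$ has a nonzero invariant vector, and it is trivial.
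\end{proof}

\begin{corollary}\label{R}
The following groups have property (R):
\begin{itemize}
\item[a)] irreducible lattices in a connected semisimple Lie group with trivial centre, no compact factors and at least two simple factors;
\item[b)] congruence subgroups of $SL(n,\cO_S)$, $n\geq2$, where $S$ is a finite or infinite set of places of a number field $k$, containing the archimedean ones, with $|S|\geq2$.
\end{itemize}
\end{corollary}

\begin{proof}
In a), let $G$ be the ambient group. In b), let $G$ be the restricted product of the groups $SL(n,k_v)$, $v\in S$, in which our group is a lattice. Write $G=G_1\times G_2$ by dividing the factors into two nonempty families. The product $K$ of the standard maximal compact subgroups gives a Gelfand pair. This is classical in a). In b) it follows from Gelfand's lemma, since transposition preserves each double coset of $K$.

Let $H$ be one of the almost simple factors of $G_i$. We use two known facts (see also \cite[Section 4]{BS1}).

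First, $\kappa_0|_H$ has no almost invariant vectors. In a) this is the strong spectral gap of irreducible lattices \cite[Introduction]{KS}. In b), strong approximation embeds $L^2_0$ in $L^2_0(SL(n,\mathbb A_k)/SL(n,k))$, and no $SL(n,k_v)$ has almost invariant vectors in the latter space \cite[Theorem 3.1]{Cl}.

Second, if a representation of such a group $H$ has no almost invariant vectors, then neither does its tensor product with any representation of $H$ \cite{Be,Go}.

We apply the second fact to $\kappa_0|_H$ and the direct sum $\tau$ of all cyclic representations of $H$. If $\mu_i$ is a symmetric probability measure on $H$ with a strictly positive density, then $\|(\kappa_0\otimes\tau)(\mu_i)\|<1$ \cite[Appendix G.4]{BHV}. Every representation is a direct sum of cyclic ones, so hypothesis b) of Proposition \ref{gap} holds.
\end{proof}

\end{document}
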